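\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Superrigidity of mostly contracting lattice actions]{Superrigidity of mostly contracting lattice actions.\\ Normal forms and extension to the ambient group}
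\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple real algebraic group of real rank at least two, and $\Gamma$ a lattice in $G$, uniform or not. Consider a smooth action of $\Gamma$ on a closed manifold $M$ of arbitrary dimension, and assume that all stationary measures of the induced $G$-action have negative Lyapunov exponents along $M$. We prove that, up to a commuting compact group, the action extends to a smooth action of the universal cover of $G$ on $M$. The hypothesis is $C^1$-open. It holds on the projective space of every proximal irreducible representation and on the real wonderful varieties of split groups, so that the conclusion applies to all small perturbations of these actions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simple, algebraically simply connected real group of real rank at least two, and $\Gamma\subset G$ a lattice. By the superrigidity theorem of Margulis \cite{Ma}, each finite-dimensional representation of $\Gamma$ is the product of a representation of $G$ and a bounded representation commuting with it. The Zimmer program \cite{Fi} asks what remains of this when the linear group is replaced by the diffeomorphism group of a closed manifold $M$. The literal analogue is false, as the action of $\mathrm{SL}(n,\Z)$ on the $n$-torus shows. One is thus led to the \emph{extension problem} of deciding from its dynamics whether a smooth action of $\Gamma$ comes from $G$.

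The known rigidity theorems in arbitrary dimension mostly concern actions which, like the one on the torus, are hyperbolic or preserve a volume \cite{FM09,BRW17,RWb}. In the absence of an invariant measure, flag manifolds appear as measurable factors \cite{NZ,BRW22}, but smooth classification results have, to our knowledge, been confined to two situations. In the first, $\dim M$ is close to the least dimension of a flag manifold of $G$ \cite{BFH,BRW24,RWa}. In the second, the action is known beforehand to be a perturbation \cite{Ka,KSp,BRW24} or a topological factor \cite{GS,BRW24} of the action on a flag manifold, where $G$ is transitive.

Let now $\alpha:\Gamma\to\Diff^\infty(M)$ be any action. It induces an action of $G$ on a bundle over $G/\Gamma$ with fibre $M$. By a theorem of Furstenberg, the stationary measures of the latter correspond to the probability measures $\nu$ invariant under a minimal parabolic subgroup $P$, see \cite{NZ}. We call $\alpha$ \emph{mostly contracting} if, for some element $a$ of the open Weyl chamber of $P$, the top Lyapunov exponent of $a$ along the fibres satisfies (Definition \ref{def:mc})
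\[
\lambda(\nu)<0\qquad\text{for all $P$-invariant }\nu .
\]
In this paper, we solve the extension problem for this class by showing that the literal analogue of Margulis' theorem holds in it. If $\widetilde\Gamma$ is the preimage of $\Gamma$ in the universal cover $\widetilde G$, then every mostly contracting action has the form (Theorem \ref{thm:main})
\[
\alpha(\gamma)=\pi(\gamma)\,\kappa(\gamma),\qquad\gamma\in\widetilde\Gamma,
\]
where $\pi$ is a smooth action of $\widetilde G$ on all of $M$, and $\kappa$ is a homomorphism into a compact group of diffeomorphisms commuting with $\pi$. For non-uniform $\Gamma$ this compact group is finite. Nothing is assumed about the dimension or topology of $M$, about minimality or invariant geometric structures, or about proximity to an algebraic model.

The class is open in the $C^1$-topology. It contains the action on $\mathbb P(E)$ for each proximal irreducible representation $E$ of $G$ and, for split $G$, the action on each smooth projective $G$-variety with a unique closed orbit. Hence all $C^1$-small perturbations of these actions extend in the above sense (Corollary \ref{cor:pert}). An example is the action of $\mathrm{SL}(n,\Z)$, $n\geq3$, on the projective space of real forms of any given degree in $n$ variables, where $G$ has in general a continuum of orbits.

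For the proof, we show that almost every fibre contains finitely many random sinks, whose basins fill it up to a null set. In normal form charts for these basins, each $g\in G$ acts by transition maps $T_y(g)$, $y\in G/\Gamma$. The main point is that, modulo a fixed algebraic group, these do not depend on $y$ (Theorem \ref{thm:trans}). They are merely smooth, so that the algebraic arguments behind linear superrigidity do not apply to them directly. We overcome this by showing that a wall of the Weyl chamber acts through a compact group on the directions it does not contract, and that the transition maps commuting with it are polynomial in the remaining directions.

We do not classify the actions $\pi$ that occur. In particular, we do not decide which of the above algebraic actions are locally rigid in the strict sense. The extension problem in the presence of zero exponents is also left open.

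Our proof rests on the normal forms of Kalinin and Sadovskaya \cite{KSa}, compare also Melnick \cite{Me}; the use of such forms in rigidity theory goes back to Katok and Spatzier \cite{KSp}. Passing from wall to wall through centralizers is the strategy of Margulis and Zimmer \cite{Ma,Zi}, and Lemma \ref{lem:hull} is a cocycle version of the initial object of Bader and Furman \cite{BF}. Lemma \ref{lem:neutral} combines Schmidt's treatment of bounded cocycles \cite{Sc} with a spectral gap argument in the spirit of Popa \cite{Po}. The term ``mostly contracting'' is taken from Barrientos and Malicet \cite{BM}, whose results for independent random maps parallel Propositions \ref{prop:open} and \ref{prop:sinks}.

\section{Mostly contracting actions}

Let $G=\mathbf G(\R)$, where $\mathbf G$ is a simply connected, almost $\R$-simple algebraic group of real rank at least two. Then $G$ is connected. Let $A$ be the identity component of a maximal split torus, $Z$ its centralizer, and $P=ZN$ a minimal parabolic subgroup with unipotent radical $N=\exp\n$. Write $N^-$ for the opposite of $N$. Roots and Lyapunov exponents are regarded as homomorphisms $A\to\R$, and $A^+$ is the closed chamber on which the roots in $\n$ are non-negative. Let $\Gamma\subset G$ be a lattice, and $m$ the invariant probability measure on $Y=G/\Gamma$. By the Howe--Moore theorem, each $b\in A\setminus\{e\}$ is mixing on $Y$. Identities involving $g\in G$ and $y\in Y$ are meant for each $g$ and almost every $y$.

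Denote by $|g|$ the displacement of a base point in the symmetric space of $G$. Choose a Borel section $s:Y\to G$ minimizing $|\cdot|$ in each coset, and define the cocycle $\beta:G\times Y\to\Gamma$ by $g\,s(y)=s(gy)\beta(g,y)$. By continuity of translations in $L^1(G)$,
\begin{equation}\label{eq:eps}
\varepsilon(g):=m\{y:\beta(g,y)\neq e\}\longrightarrow0\qquad\text{as }g\to e.
\end{equation}
Let $M$ be a closed Riemannian manifold of dimension $d\ge1$ and volume one, and $\alpha:\Gamma\to\Diff^\infty(M)$ a homomorphism. The induced action of $G$ on $Y\times M$ is
\[
g(y,x)=(gy,f_{g,y}(x)),\qquad f_{g,y}:=\alpha(\beta(g,y)).
\]
The word length of $\gamma\in\Gamma$ is $O(1+|\gamma|)$ by \cite{LMR}, and $|s(\cdot)|$ is integrable, see \cite[Section 2]{Sh}. For each $l$ we therefore have the integrable bound
\begin{equation}\label{eq:int}
\log\|f_{g,y}^{\pm1}\|_{C^l}\leq C_l\,(1+|g|+|s(y)|).
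\end{equation}

Let $\cP$ be the set of probability measures on $Y\times M$ projecting to $m$, with the weak topology defined by the test functions in $L^1(Y;C(M))$. It is compact, convex and metrizable, and by \eqref{eq:eps} the group $G$ acts continuously on it. If $B\subset Y\times M$ is measurable with open fibres $B_y$, then $\nu\mapsto\nu(B)$ is lower semicontinuous, the indicator function of $B$ being an increasing limit of test functions. Given $a\in A$ and an $a$-invariant $\nu\in\cP$, put
\[
\lambda(\nu):=\lim_{n\to\infty}\frac1n\int\log\|D_xf_{a^n,y}\|\,d\nu(y,x).
\]
By subadditivity the limit is an infimum, so $\lambda$ is affine and upper semicontinuous.

\begin{definition}\label{def:mc}
The action $\alpha$ is \emph{mostly contracting} if, for some $a$ in the interior of $A^+$, one has $\lambda(\nu)<0$ for all $P$-invariant $\nu\in\cP$.
\end{definition}

\begin{proposition}\label{prop:open}
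Mostly contracting actions form an open set in the topology of $C^1$-convergence on a finite generating set of $\Gamma$.
\end{proposition}

\begin{proof}
Fix $a$. Let $\alpha_j\to\alpha$, and let $\nu_j\in\cP$ be $P$-invariant for $\alpha_j$ with non-negative exponent. We may assume $\nu_j\to\nu$. For $l=1$ the bound \eqref{eq:int} is uniform in $j$. By dominated convergence, the translates of a test function and the functions $\log\|D_xf_{a^n,y}\|$ formed with $\alpha_j$ converge in $L^1(Y;C(M))$ to those formed with $\alpha$. Hence $\nu$ is $P$-invariant for $\alpha$, and $\lambda(\nu)\ge0$.
\end{proof}

An irreducible real representation $E$ of $G$ is called \emph{proximal} if $E^N$ is a line, which is automatic for split $G$.

\begin{proposition}\label{prop:ex}
The natural action of $\Gamma$ on $M$ is mostly contracting if
\begin{enumerate}
\item[(a)] $M=\mathbb P(E)$ for a non-trivial proximal irreducible representation $E$ of $G$, or
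\item[(b)] $G$ is split, and $M\neq\emptyset$ is the real locus of a smooth, geometrically irreducible, projective $\mathbf G$-variety $\mathbf X$ of positive dimension with a unique closed orbit.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $(y,x)\mapsto s(y)x$ is $G$-equivariant, and $f_{a^n,y}=s(a^ny)^{-1}a^ns(y)$. Since $|s(\cdot)|$ is integrable, it suffices to show that the only $P$-invariant probability measure on $M$ is a point mass at which the derivative of $a$ has spectral radius less than one. In projective space, each orbit of a one-parameter subgroup of $A$ or $N$ converges to a fixed point. By Poincar\'e recurrence, such a measure is thus carried by the $AN$-fixed points. In case (a) the only one is the highest weight line, which is attracting for $a$.

In case (b), $AN$ is Zariski dense in a Borel subgroup, which has a unique fixed point $x_0$. Take $a$ on a regular dominant cocharacter. Its fixed locus in $\mathbf X$ has a component $\mathbf F$ along which no tangent vector is expanded, namely the one with open Bia\l ynicki-Birula cell. The root vectors in $\n$ are expanded by $a$, so their vector fields vanish on $\mathbf F$. Hence $x_0$ is the only fixed point of the maximal torus in the projective variety $\mathbf F$, and $\mathbf F=\{x_0\}$. Thus $a$ contracts $T_{x_0}\mathbf X$.
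\end{proof}

Case (b) includes the real loci of wonderful varieties \cite{AC}. The local structure of a contracting measure is described by the following known result.

\begin{theorem}[{\cite[Theorem II]{RuW}, \cite[Theorem 2.3, Corollary 2.4]{KSa}}]\label{thm:nf}
Let $\nu\in\cP$ be $a$-invariant and ergodic, with $\lambda(\nu)<0$.
\begin{enumerate}
\item The conditional measures $\nu_y$ are uniform on finite sets $S^\nu_y\subset M$ of constant cardinality.
\item For $\nu$-almost every $\xi=(y,x)$, the set
\[
W_\xi:=\{x'\in M:\dist(f_{a^n,y}x',f_{a^n,y}x)\to0\text{ as }n\to\infty\}
\]
is open, and the convergence is exponential.
\item There are smooth diffeomorphisms $\phi_\xi:(\R^d,0)\to(W_\xi,x)$, measurable in $\xi$, such that $\phi_{b\xi}^{-1}\circ f_{b,y}\circ\phi_\xi$ is a polynomial automorphism for each $b\in A$ preserving $\nu$. It preserves the filtration of polynomials by weighted degree, the coordinates being weighted by the absolute values of the Lyapunov exponents of $a$.\qed
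\end{enumerate}
\end{theorem}

The integrability and temperedness required in these references follow from \eqref{eq:int}. The charts of \cite[Theorem 2.3]{KSa} are local, and are extended to $W_\xi$ by iterating $a$ as in \cite[Theorem 2.5]{KSa}.

From now on $\alpha$ is mostly contracting, and $a$ is as in Definition \ref{def:mc}. Let $\cI\subset\cP$ be the compact convex set of measures invariant under $a$ and $N$.

\begin{proposition}\label{prop:sinks}
The set $\cI$ has finitely many extreme points. Each of them is $A$-invariant and satisfies the hypotheses of Theorem \ref{thm:nf}. If $S_y$ denotes the union of the corresponding sets $S_y^\nu$, then the sets $W_{(y,x)}$, $x\in S_y$, are pairwise disjoint.
\end{proposition}

\begin{proof}
The amenable group $Z$ preserves $\cI$ and, by \eqref{eq:int}, the function $\lambda$. If the compact convex set $\{\nu\in\cI:\lambda(\nu)\geq0\}$ were non-empty, it would contain a $Z$-fixed, hence $P$-invariant measure. So $\lambda<0$ on $\cI$.

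Let $\nu$ be extreme, and $D$ an $a$-invariant set with $\nu(D)>0$. By Mautner's lemma $D$ is essentially $N$-invariant, and $\nu_y(D_y)$ is constant since $a$ is ergodic on $Y$. The normalized restriction of $\nu$ to $D$ therefore lies in $\cI$, and $\nu(D)=1$. Thus $\nu$ is $a$-ergodic.

Let $\nu,\nu'$ be extreme. If they differ, $S^\nu_y$ and $S_y^{\nu'}$ are disjoint by ergodicity. The least distance between distinct points of $S^\nu_y\cup S^{\nu'}_y$ does not tend to zero along almost any $a$-orbit, by recurrence. So the sets $W_\xi$ of these points are disjoint. Let $B^\nu$ be the set with fibres $\bigcup_{x\in S_y^\nu}W_{(y,x)}$. The $B^\nu$ are essentially disjoint and have positive $m\otimes\vol$-measure, so there are only countably many extreme points. If distinct ones $\nu_j$ converged to $\mu\in\cI$, then $\mu(B^\nu)\leq\liminf\nu_j(B^\nu)=0$ for each extreme $\nu$. This is impossible, as $\mu$ is a countable convex combination of extreme points by Choquet's theorem. Finally, the connected group $A$ acts trivially on the finite set of extreme points.
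\end{proof}

Put $B_y:=\bigcup_{x\in S_y}W_{(y,x)}$, and let $S\subset B\subset Y\times M$ be the sets with fibres $S_y$ and $B_y$. The set $S$ is invariant under $AN$, and $B$ under $A$.

\begin{proposition}\label{prop:full}
Each $x\in M$ lies in $B_y$ for almost every $y$. In particular, almost every $B_y$ is conull in $M$. If $B$ is the increasing union of measurable sets $B^j$ with open fibres, then $(b_*(m\otimes\vol))(B^j)\to1$ uniformly in $b\in A^+$.
\end{proposition}

\begin{proof}
Give $\n$ a Euclidean norm for which the root spaces are orthogonal, and put $\omega(t):=2\sup\{\varepsilon(\exp X):X\in\n,\ |X|\leq t\}$. With the total variation norm, let
\[
\cK:=\{\nu\in\cP:\|(\exp X)_*\nu-\nu\|\leq\omega(|X|)\text{ for all }X\in\n\}.
\]
This set is compact and contains all product measures in $\cP$. For $\nu\in\cK$ and $b\in A$ one has
\[
\|(\exp X)_*b_*\nu-b_*\nu\|\leq\omega(|\Ad(b^{-1})X|).
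\]
Hence $\cK$ is stable under $A^+$, and by \eqref{eq:eps} each limit point $\mu$ of the Ces\`aro averages of $a^n_*\nu$ lies in $\cI$. Since $B$ is $a$-invariant, semicontinuity gives $\nu(B)\geq\mu(B)=1$. Taking $\nu=m\otimes\delta_x$ proves the first assertion, and Fubini's theorem the second. The lower semicontinuous functions $\nu\mapsto\nu(B^j)$ increase to $1$ on the compact set $\cK$, hence do so uniformly.
\end{proof}

\section{Transition maps between normal form charts}

In this section we describe the action of $G$ in suitable charts of the sets $B_y$. We begin with the elements of $A$, pass to the root subgroups, and then to the whole group.

A Lie group will be called \emph{algebraic} if it is an open subgroup of the real points of a linear algebraic group. Algebraic subgroups are stable under intersections, images and normalizers, and satisfy the descending chain condition. A Borel action is \emph{tame} if its orbit space is countably separated. Algebraic actions are tame, their orbits being locally closed. We shall use the cocycle reduction lemma \cite[5.2.11]{Zi}: a map from an ergodic system to a tame space which is equivariant for a cocycle takes almost all its values in one orbit, and the cocycle is cohomologous to one with values in a stabilizer. A family of measurable maps on $Y$ is \emph{tight} if the family of their distributions is.

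\subsection{The diagonal case}

For $\xi=(y,x)\in S$, let $\cO_\xi$ be the algebra of functions on $W_\xi$ that are polynomial in the chart $\phi_\xi$. By \eqref{eq:int}, the Oseledets theorem for abelian groups \cite{BRW23} applies to the action of $A$ on the jets of functions along $S$, of any fixed order. It grades the jets by homomorphisms $\chi:A\to\R$, in such a way that pull-back by $f_{b^n,y}$ multiplies norms in the component of weight $\chi$ by $e^{n\chi(b)+o(|n|)}$ as $n\to\pm\infty$. This characterization shows that the grading is compatible with truncation and with products. The polynomials of bounded weighted degree form an invariant, hence graded, subbundle of the jets of sufficiently high order. Consequently, $\cO_\xi$ is a graded algebra, and $A$ preserves the grading.

The ideal $\fm\subset\cO_\xi$ of $x$ is graded, and all weights in $\fm/\fm^2=T_x^*M$ satisfy $\chi(a)<0$. A given weight therefore does not occur in $\fm^j$ for large $j$. It follows that homogeneous lifts of a homogeneous basis of $\fm/\fm^2$ generate $\cO_\xi$, and so form global coordinates on $W_\xi$. We choose such coordinates measurably and enumerate the $k$ points of $S_y$, one extreme point of $\cI$ after another. This gives diffeomorphisms
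\[
\psi_y:V\longrightarrow B_y,\qquad V:=\{1,\dots,k\}\times\R^d,
\]
which send the $k$ origins to $S_y$. The weights $\chi$ of the coordinates do not depend on $y$. Let $\rho$ be the action of $A$ on $V$ multiplying each coordinate by the corresponding $e^{\chi}$.

Let $R$ be the group of polynomial automorphisms of $V$ commuting with $\rho(A)$; they may permute the components. It is the automorphism group of the graded algebra $\R[V]$, and is algebraic. Its elements $r$ have bounded degree and a constant Jacobian on each component. We write $\|\cdot\|$ for the largest modulus of a coefficient. By the generation argument above, a coefficientwise limit of elements of $R$ belongs to $R$ provided that its Jacobians do not vanish.

\begin{definition}
The \emph{transition maps} of $g\in G$ are $T_y(g):=\psi_{gy}^{-1}\circ f_{g,y}\circ\psi_y$, $y\in Y$.
\end{definition}

By Proposition \ref{prop:full}, these are diffeomorphisms between conull open subsets of $V$. They form a cocycle with values in the Polish group $\cB\supset R$ of automorphisms of $V$ preserving the Lebesgue measure class, taken modulo null sets. For $b\in A$ we have $T_y(b)\in R$, and we denote this element by $c(b,y)$. Comparing the norm on jets with the norm on coefficients, we obtain a measurable function $\Lambda$ on $Y$ such that
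\begin{equation}\label{eq:osel}
\Big|\log\frac{\|u\circ c(b^n,y)\|}{\|u\|}-n\chi(b)\Big|\leq\Lambda(b^ny)+o(n),\qquad n\to\infty,
\end{equation}
for each coordinate weight $\chi$, uniformly in the polynomials $u\neq0$ of weight $\chi$. Note that $\Lambda(b^ny)=o(n)$ in measure. We are free to \emph{change charts}, that is, to replace $\psi_y$ by $\psi_y\circ r(y)$ with $r:Y\to R$ measurable.

\begin{lemma}\label{lem:tight}
The functions $\|c(b,\cdot)\|$, $b\in A^+$, form a tight family. All weights are non-positive on $A^+$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:full} to $B^j=\{(y,\psi_y(v)):|v|<j\}$. It shows that the maps $(y,v)\mapsto c(b,y)v$, $b\in A^+$, are tight for a probability measure equivalent to the product of $m$ and Lebesgue measure. So they are tight for the restriction of this product to the unit balls. A polynomial of bounded degree that is bounded by $t$ on half of a unit ball has coefficients $O(t)$, whence the first assertion. The second follows from it by \eqref{eq:osel}.
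\end{proof}

We next normalize the charts. Let $b\in A\setminus\{e\}$, let $Q$ be an algebraic group, and $c:Y\to Q$ a measurable map. A \emph{reduction} of $c$ over $b$ consists of an algebraic subgroup $H\subset Q$ and a measurable map $\sigma:Y\to Q/H$ such that
\[
c(y)\sigma(y)=\sigma(by)\theta\qquad\text{for some constant }\theta\in N_Q(H).
\]
It \emph{dominates} a reduction $(H',\sigma')$ if $t^{-1}Ht\subset H'$ and $\sigma'(y)=\sigma(y)tH'$ for some $t\in Q$. It is \emph{minimal} if it dominates all reductions.

\begin{lemma}\label{lem:hull}
Minimal reductions exist. A minimal reduction of $c(a,\cdot)$ over $a$ is a minimal reduction of $c(b,\cdot)$ over $b$ for every $b\in A\setminus\{e\}$.
\end{lemma}

\begin{proof}
Choose a reduction $(H,\sigma)$ with $H$ minimal under inclusion, and let $(H',\sigma')$ be another one. Let $\theta,\theta'$ be their constants, and $\Theta\subset N_Q(H)\times N_Q(H')$ the smallest algebraic subgroup containing $(\theta,\theta')$; it is abelian. The action of $Q\times\Theta$ on $Q/H\times Q/H'$ is tame, so $(\sigma,\sigma')$ takes its values in one orbit. The quotient of this orbit by $Q$ is an abelian Lie group, and the resulting map from $Y$ to it intertwines $b$ with a translation. Composing it with characters gives eigenfunctions of $b$, so by mixing it is constant. Thus $(\sigma,\sigma')$ takes its values in a single $Q$-orbit
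\[
Q\cdot(H,tH')\simeq Q/(H\cap tH't^{-1}).
\]
The element $(\theta,\theta')$ acts on this orbit by a $Q$-equivariant bijection, so we have a reduction to $H\cap tH't^{-1}$. By the choice of $H$ this group is $H$, and $(H,\sigma)$ dominates $(H',\sigma')$.

Now let $(H,\sigma)$ be minimal for $c(b,\cdot)$, and $b'\in A$. Then $y\mapsto c(b',y)^{-1}\sigma(b'y)$ is again a reduction to $H$. It thus equals $\sigma(y)t$ with $t^{-1}Ht\subset H$, and $t$ normalizes $H$ by the chain condition. So $(H,\sigma)$ is a reduction of $c(b',\cdot)$ over $b'$. In particular, minimal reductions over $a$ and over $b$ are reductions over both elements, and dominate each other.
\end{proof}

Changing charts by a measurable lift of a minimal reduction, we obtain an algebraic subgroup $H\subset R$ such that
\begin{equation}\label{eq:norm}
\text{the constant map $y\mapsto H\in R/H$ is a minimal reduction of $c(b,\cdot)$ for all $b\in A\setminus\{e\}$.}
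\end{equation}

\subsection{The case of a root subgroup}\label{sec:root}

Fix a simple root $\eta$, and let $U_{\pm\eta}$ be the groups with Lie algebras $\g_{\pm\eta}+\g_{\pm2\eta}$. As the rank is at least two, we can fix $b\in A^+\setminus\{e\}$ with $\eta(b)=0$. For $h\in U_\eta\cup U_{-\eta}$ we abbreviate
\[
T_y:=T_y(h),\qquad r_n:=c(b^n,y),\qquad r_n':=c(b^n,hy).
\]
Since $b$ commutes with $h$, we have, with equality of domains,
\begin{equation}\label{eq:inter}
T_{b^ny}\circ r_n=r'_n\circ T_y.
\end{equation}

\begin{lemma}\label{lem:origins}
The map $T_y$ is defined at the $k$ origins, and sends them to distinct components of $V$.
\end{lemma}

\begin{proof}
If $h\in N$, then $T_y$ permutes the origins because $S$ is $N$-invariant. If $h\in N^-$, then $h_n:=a^nha^{-n}\to e$. By \eqref{eq:eps} and the continuity of translations in measure, the set of $y'$ for which $T_{y'}(h_n)$ is defined on the closed unit balls has measure tending to one. Further, $\|c(a^n,y)\|\to0$ in measure by \eqref{eq:osel}, and
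\[
T_{a^ny}(h_n)\circ c(a^n,y)=c(a^n,hy)\circ T_y(h)
\]
with equality of domains. So the domain of $T_y(h)$ contains every compact set. The same applies to $h^{-1}$, and $T_y(h)$ is a diffeomorphism of $V$.
\end{proof}

By Lemma \ref{lem:tight}, the coordinates on each component of $V$ split as $(z,w)$, where $\chi(b)=0$ for the $z_i$ and $\chi(b)<0$ for the $w_j$. The group $R$ commutes with the projection $p=\lim\rho(b^n)$ of $V$ onto $V^0:=\{w=0\}$. Its elements therefore have the form
\[
r(z,w)=(r^0(z),r^1(z,w)),\qquad r^1(z,0)=0.
\]
Let $R^0$ be the image of the algebraic homomorphism $r\mapsto r^0$.

\begin{lemma}\label{lem:neutral}
After a change of charts, $c(b,y)^0$ lies in a fixed compact subgroup $K\subset R^0$.
\end{lemma}

\begin{proof}
Let $J(r)$ be the sum of the constants $\log|\det Dr^0|$ over the $k$ components of $V^0$. This is a homomorphism $R\to\R$. We put $J_n(y):=J(r_n)$, and show first that the $J_n$ are almost invariant under $U_{\pm\eta}$, and then that they are tight.

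By \eqref{eq:osel} there is $\delta>0$ such that, in measure, $\|(r_n^0)^{\pm1}\|\le e^{o(n)}$ and $\|r_n^1\|=O(e^{-\delta n})$; the same holds for $r_n'$. By \eqref{eq:inter}, the $w$-parts of the images of the origins under $T_{b^ny}$ then tend to zero in measure. Their distribution is independent of $n$, so $T_y$ maps the origins into $V^0$. Along $V^0$, the derivatives of the elements of $R$ are block diagonal. Differentiating the $z$-part of \eqref{eq:inter} at an origin thus gives
\[
\partial_wT^z_y=(Dr_n'^0)^{-1}\,\partial_wT^z_{b^ny}\,\partial_wr_n^1,\qquad
\partial_zT^z_{b^ny}\,Dr_n^0=Dr_n'^0\,\partial_zT^z_y .
\]
The right-hand side of the first identity tends to zero in measure, so $\partial_wT_y^z=0$. Hence $\partial_zT^z_y$ is surjective at each origin, and by Lemma \ref{lem:origins} and a count of dimensions it is invertible. If $\varphi(y)$ is the sum of $\log|\det\partial_zT_y^z|$ over the origins, the second identity yields
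\begin{equation}\label{eq:cob}
J_n(hy)-J_n(y)=\varphi(b^ny)-\varphi(y).
\end{equation}

Choose a finite symmetric set $\Sigma\subset U_\eta\cup U_{-\eta}$ generating a discrete non-abelian free group. By \cite{Co}, some tensor power of $L^2_0(Y)$ is contained in a multiple of $L^2(G)$. So this free group has no almost invariant vectors in $L^2_0(Y)$, and there is $C$ such that
\[
m(D)\leq C\sum_{h\in\Sigma}m(D\setminus h^{-1}D)\qquad\text{whenever }m(D)\leq1/2 .
\]
Given $\epsilon>0$, \eqref{eq:cob} provides $t>0$ with $m\{|J_n\circ h-J_n|>t\}<\epsilon$ for all $n$ and all $h\in\Sigma$. Let $\mu_n$ be a median of $J_n$, and $D_j:=\{J_n>\mu_n+jt\}$ for $j\ge0$. Then
\[
m(D_j)\leq C|\Sigma|\,\big(m(D_j\setminus D_{j+1})+\epsilon\big),
\]
and averaging over $j<l$ gives $m(D_l)\leq C|\Sigma|(1/l+\epsilon)$. The same applies to $-J_n$, so the family $J_n-\mu_n$ is tight. As $J_{n+n'}=J_n\circ b^{n'}+J_{n'}$, the numbers $\mu_{n+n'}-\mu_n-\mu_{n'}$ are bounded. Hence $\mu_n$ differs from a linear function of $n$ by a bounded amount. Since $J_n=o(n)$ in measure, $\mu_n$ is bounded, and the $J_n$ are tight.

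The elements of $R^0$ with bounded coefficients and bounded $J$ form a compact set. So by Lemma \ref{lem:tight} the maps $y\mapsto r_n^0$ are tight in $R^0$. The Ces\`aro averages of $m\otimes\delta_e$ under the skew product on $Y\times R^0$ therefore accumulate at an invariant probability measure. Its disintegration is an equivariant map from $Y$ to the probability measures on $R^0$. On these, $R^0$ acts properly, hence tamely and with compact stabilizers. The cocycle reduction lemma concludes the proof.
\end{proof}

Let $R\times R$ act on $\cB$ by $(r,r')\cdot T=r'Tr^{-1}$, and put $\hat c(y):=(c(b,y),c(b,hy))$. Then \eqref{eq:inter} reads $T_{by}=\hat c(y)\cdot T_y$. The following statement is the core of the proof.

\begin{proposition}\label{prop:orbit}
There are $T\in\cB$, an algebraic subgroup $\Delta\subset R\times R$ fixing $T$, and a measurable map $\sigma:Y\to(R\times R)/\Delta$ such that $\sigma(by)=\hat c(y)\sigma(y)$ and $T_y=\sigma(y)\cdot T$.
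\end{proposition}

\begin{proof}
The assertion is unaffected by changes of charts. By Lemma \ref{lem:neutral} we may thus assume, for this proof only, that $c(b,y)$ lies in $R_1:=\{r\in R:r^0\in K\}$. We give a coordinate of weight $\chi$ the degree $-\chi(b)$, so that the $z_i$ have degree zero. The group $R$ preserves this grading.

Apply Poincar\'e recurrence to the skew product on $Y\times K\times K$ defined by $\hat c$. For almost every $y$ it gives a sequence $n\to\infty$ along which
\[
r_n^0,\,r_n'^0\to\mathrm{id},\qquad\psi_{b^ny}\to\psi_y,\qquad\psi_{hb^ny}\to\psi_{hy},\qquad\beta(h,b^ny)=\beta(h,y),
\]
and $\Lambda(b^ny)$, $\Lambda(hb^ny)$ stay bounded. The charts converge here in $C^\infty$ on compact sets. We restrict $n$ to this sequence. By \eqref{eq:osel}, both $r_n$ and $r'_n$ converge to $p$.

If $T_yv=v'$, then $f_{h,y}\psi_{b^ny}(r_nv)=\psi_{hb^ny}(r_n'v')$. In the limit $f_{h,y}\psi_y(pv)=\psi_{hy}(pv')$, so $pv$ lies in the domain of $T_y$. Conversely, let $(z,0)$ lie in this domain. For large $n$ the maps $T_{b^ny}$ are defined on a fixed ball around $(z,0)$, and converge there in $C^\infty$. Since $r_n(z,w)\to(z,0)$, it follows from \eqref{eq:inter} that $T_y$ is defined on the whole fibre $p^{-1}(z)$.

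Let $u$ be a coordinate of degree $q$. On this fibre we then have
\[
u(T_y(z,w))=\Phi_n(r_n^1(z,w)),\qquad\Phi_n(w):=(u\circ r_n'^{-1})\big(T_{b^ny}(r_n^0z,w)\big).
\]
By \eqref{eq:osel}, each $C^l$-norm of $\Phi_n$ on a fixed ball around $0$ is at most $e^{nq+o(n)}$. A monomial in $w$ of degree $q'$ becomes, on substituting $r_n^1(z,w)$, a polynomial of degree $q'$ with coefficients at most $e^{-nq'+o(n)}$. In the Taylor expansion of $\Phi_n$ at $0$ to a sufficiently high order, the remainder and the monomials of degree greater than $q$ thus contribute terms tending to zero. So $u(T_y(z,\cdot))$ is a locally uniform limit of polynomials of degree at most $q$, and is itself such a polynomial.

For each component of $V$, consider the polynomial maps from its $w$-space to $V$ whose pull-back does not increase degrees. They form a finite union of finite-dimensional vector spaces. Let $\cE\to V^0$ be the variety having these as fibres, on which $R\times R$ acts algebraically. Let $\cF$ be the space of its measurable sections modulo null sets. We have shown that $T_y\in\cF$.

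It remains to see that $R_1\times R_1$ acts tamely on $\cF$ with algebraic stabilizers, since the cocycle reduction lemma then gives the assertion. Let $R_2$ be the kernel of $r\mapsto r^0$. The algebraic group $R_2\times R_2$ acts on sections pointwise. By a theorem of Margulis \cite[3.3.1]{Zi}, the pointwise action of an algebraic group on measurable maps into a variety is tame. The compact group $K\times K$ acts on the countably separated quotient $\cF/(R_2\times R_2)$, and such an action is tame with closed stabilizers \cite[2.1.20, 2.1.21]{Zi}. Hence $R_1\times R_1$ acts tamely.

Let $\Delta\subset R_1\times R_1$ be the stabilizer of a section, and $\Delta_2:=\Delta\cap(R_2\times R_2)$. The group $\Delta_2$ is the pointwise stabilizer of the essential range of the section, so it is Zariski closed. The quotient $\Delta/\Delta_2$ is a stabilizer in $K\times K$, hence compact. Compact subgroups of the algebraic group $N_{R\times R}(\Delta_2)/\Delta_2$ are algebraic, and therefore so is $\Delta$.
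\end{proof}

\subsection{The general case}

We return to the charts normalized by \eqref{eq:norm}. Let $h$ and $b$ be as in Section \ref{sec:root}, and let $(\hat H,\hat\sigma)$ be a minimal reduction of $\hat c$ over $b$. It dominates the constant reduction to $H\times H$. After translating it by a constant we may therefore assume
\[
\hat H\subset H\times H,\qquad\hat\sigma(y)\in(H\times H)/\hat H.
\]
The first component of $\hat\sigma(y)$ and the second component of $\hat\sigma(h^{-1}y)$ are reductions of $c(b,\cdot)$ to the two projections of $\hat H$. By \eqref{eq:norm}, each of these subgroups of $H$ contains a conjugate of $H$, so both are equal to $H$.

On the other hand, $(\hat H,\hat\sigma)$ dominates the reduction $(\Delta,\sigma)$ of Proposition \ref{prop:orbit}. Hence $T_y(h)=\hat\sigma(y)\cdot T'$ for some $T'\in\cB$ fixed by $\hat H$. This means that $T'rT'^{-1}=r'$ for all $(r,r')\in\hat H$. Consequently $T'$ normalizes $H$, and $T_y(h)\in HT'H=T'H$.

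By the cocycle identity, the elements $g\in G$ for which $T_y(g)$ lies almost surely in a single coset of $H$ in $N_{\cB}(H)$ form a subgroup. It contains $U_{\pm\eta}$ for each simple root $\eta$, and these groups generate $G$. We have thereby proved

\begin{theorem}\label{thm:trans}
Let $\alpha$ be mostly contracting. There are charts $\psi_y$, an algebraic subgroup $H\subset R$, and a homomorphism $\tau:G\to N_\cB(H)/H$ such that $T_y(g)\in\tau(g)$ for each $g\in G$ and almost every $y\in Y$.\qed
\end{theorem}

\section{Extension to the ambient group}

\subsection{A Lie group of symmetries}

For $h=s(y)\gamma\in G$ with $\gamma\in\Gamma$, put $\Psi_h:=\alpha(\gamma)^{-1}\circ\psi_y$. These are open embeddings $V\to M$ with conull image, and
\begin{equation}\label{eq:Psi}
\Psi_{h\gamma}=\alpha(\gamma)^{-1}\circ\Psi_h\quad(\gamma\in\Gamma),\qquad\Psi_{th}^{-1}\circ\Psi_h=T_{h\Gamma}(t)\quad(t\in G).
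\end{equation}
By Proposition \ref{prop:full}, each point of $M$ lies in the image of $\Psi_h$ for almost every $h$. So the images of any conull family of the $\Psi_h$ cover $M$. Consider the symmetry group of this atlas,
\[
L:=\{(g,F)\in G\times\Diff^\infty(M):F\circ\Psi_{hg}\in\Psi_hH\text{ for almost every }h\in G\}.
\]
By \eqref{eq:Psi} we have a homomorphism $\iota:\Gamma\to L$, $\iota(\gamma)=(\gamma,\alpha(\gamma))$.

\begin{proposition}\label{prop:Lie}
The group $L$ is a Lie group with finitely many components, and is an extension of $G$ by $H$. It acts smoothly on $M$.
\end{proposition}

\begin{proof}
Fix $g\in G$. By Theorem \ref{thm:trans} and \eqref{eq:Psi}, the Borel condition
\[
\Psi_{th_0}^{-1}\,\Psi_{h_0}\,r\,\Psi_{h_0g}^{-1}\,\Psi_{th_0g}\in H
\]
holds for almost all $(t,h_0,r)\in G\times G\times H$. For almost every $(h_0,r)$, the measurable automorphism
\begin{equation}\label{eq:F}
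F:=\Psi_{h_0}\circ r\circ\Psi_{h_0g}^{-1}
\end{equation}
of $M$ therefore satisfies $F\circ\Psi_{hg}\in\Psi_hH$ modulo null sets, for almost every $h$. So $F$ agrees almost everywhere with a smooth map on the image of $\Psi_{hg}$, and $F^{-1}$ does so on the image of $\Psi_h$. Both families of open sets cover $M$, and the smooth maps agree on overlaps by continuity. Hence $F$ is a diffeomorphism, and $(g,F)\in L$. Thus $L\to G$ is surjective.

Next, each set $\Psi_hH$ is closed in the space of open embeddings $V\to M$, and is homeomorphic to $H$. Indeed, if $\Psi_hr_n\to\Psi'$, then $r_n\to\Psi_h^{-1}\Psi'$ on a dense open subset of $V$. So the coefficients of $r_n$ converge, the Jacobians of the limit do not vanish, and $r_n$ converges in $H$.

If $(g_n,F_n)\in L$ converges to $(g,F)$, then along a subsequence $\Psi_{hg_n}\to\Psi_{hg}$ for almost every $h$, and hence $(g,F)\in L$. So $L$ is closed, and is a Polish group. Let $L_1$ be the kernel of $L\to G$. Using a countable dense subset of $L_1$, we see that for almost every $h_0$ the formula $F\mapsto\Psi_{h_0}^{-1}F\Psi_{h_0}$ defines a continuous injective homomorphism $L_1\to H$. By \eqref{eq:F} with $g=e$, its image is conull for almost every $h_0$, and is then all of $H$.

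The open mapping theorem for Polish groups now gives $L_1\simeq H$ and $L/L_1\simeq G$ as topological groups. An extension of one Lie group by another is a Lie group, and a continuous action of a Lie group by smooth diffeomorphisms is smooth \cite{MZ}. Finally, $G$ is connected and $H$ has finitely many components.
\end{proof}

\subsection{Superrigidity}

Let $\widetilde G$ be the universal cover of $G$, and $\widetilde\Gamma\subset\widetilde G$ the preimage of $\Gamma$. We regard $\alpha$ and $\iota$ as homomorphisms on $\widetilde\Gamma$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be the group of real points of a simply connected, almost $\R$-simple algebraic group of real rank at least two, and $\Gamma\subset G$ a lattice. Let $\alpha$ be a smooth, mostly contracting action of $\Gamma$ on a closed manifold $M$. Then there are a smooth action $\pi$ of $\widetilde G$ on $M$, a compact Lie group $C\subset\Diff^\infty(M)$ commuting with $\pi$, and a homomorphism $\kappa:\widetilde\Gamma\to C$ such that
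\[
\alpha(\gamma)=\pi(\gamma)\,\kappa(\gamma)\qquad\text{for all }\gamma\in\widetilde\Gamma .
\]
If $\Gamma$ is non-uniform, $C$ can be taken to be finite.
\end{theorem}

\begin{proof}
Let $\fl$ be the Lie algebra of $L$, and $Q$ the real Zariski closure of $\Ad(L)$. Margulis' theorem, in the form \cite[Theorem 3.7]{FM03}, gives
\[
\Ad\iota(\gamma)=\pi_1(\gamma)\pi_2(\gamma),\qquad\gamma\in\Gamma,
\]
with commuting homomorphisms $\pi_1:G\to Q$ and $\pi_2:\Gamma\to Q$, the first continuous and the second bounded. The Lie algebra of $Q$ is the algebraic hull of $\ad\fl$, and so has the same derived algebra. Hence $d\pi_1(\g)\subset\ad\fl$. As $\g$ is semisimple, $d\pi_1$ lifts uniquely through the central extension $\fl\to\ad\fl$. The lift integrates to a homomorphism $\pi:\widetilde G\to L$.

For $\gamma\in\widetilde\Gamma$ put $\kappa(\gamma):=\pi(\gamma)^{-1}\iota(\gamma)$. Then $\Ad\kappa(\gamma)=\pi_2(\gamma)$ commutes with $\pi_1$. So $\Ad\kappa(\gamma)\circ d\pi$ is another lift of $d\pi_1$, and equals $d\pi$. Thus $\kappa(\gamma)$ commutes with $\pi(\widetilde G)$, and $\kappa$ is a homomorphism.

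Let $C\subset L$ be the closure of its image. The group $L$ maps onto an open subgroup of the automorphism group of the semisimple algebra $\fl/\operatorname{rad}\fl$, with virtually solvable kernel. The image of $C$ under this map is relatively compact, so $C$ is amenable. But $\widetilde\Gamma$ is a lattice in the Kazhdan group $\widetilde G$, so $C$ has property (T). It is therefore compact \cite{BHV}.

If $\Gamma$ is non-uniform, its bounded linear representations have finite image \cite[Chapter 16]{Mo}. The kernel of $\widetilde\Gamma\to\Gamma$ is central, so $\kappa$ induces a homomorphism from $\Gamma$ to the quotient of $C$ by its centre. Hence the Kazhdan group $\kappa(\widetilde\Gamma)$ is virtually abelian, and thus finite. The theorem follows on composing $\pi$ and $\kappa$ with the action of $L$ on $M$.
\end{proof}

Together with Propositions \ref{prop:open} and \ref{prop:ex}, this yields

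\begin{corollary}\label{cor:pert}
Let $M$ be as in Proposition \ref{prop:ex}, and $\Gamma\subset G$ any lattice. Every smooth action of $\Gamma$ on $M$ that is sufficiently $C^1$-close to the natural one has the form $\pi\kappa$ of Theorem \ref{thm:main}. If $\Gamma$ is non-uniform, it agrees on a subgroup of finite index in $\widetilde\Gamma$ with a smooth action of $\widetilde G$.\qed
\end{corollary}

\begin{remark}\hspace{0cm}
\begin{enumerate}
\item Compact twists do occur. Let $G=\mathrm{Spin}(q)$ for a real quadratic form $q$ of Witt index at least two in $n\geq5$ variables, and let $M\subset\mathbb P(\R^n\oplus\R^l)$ be the quadric $q(x)+|x'|^2=0$. The group $\mathrm O(l)$ commutes with $G$ and fixes the only $AN$-fixed point of $M$, which is attracting. Averaging measures over $\mathrm O(l)$ in the proof of Proposition \ref{prop:ex} shows that $\gamma\mapsto\gamma\,\kappa(\gamma)$ is mostly contracting for every homomorphism $\kappa:\Gamma\to\mathrm O(l)$.
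\item The rank condition cannot be dropped. Propositions \ref{prop:open} and \ref{prop:ex} hold, with the same proofs, for a cocompact surface group in $\mathrm{SL}(2,\R)$. Its small non-trivial deformations in $\mathrm{SL}(2,\R)$ thus give mostly contracting actions on the circle, and these are not of the form $\pi\kappa$.
\end{enumerate}
\end{remark}

\begin{thebibliography}{BRW24}

\bibitem[AC]{AC} D.~Akhiezer and S.~Cupit-Foutou, \emph{On the canonical real structure on wonderful varieties}, J. Reine Angew. Math. \textbf{693} (2014).

\bibitem[BF]{BF} U.~Bader and A.~Furman, \emph{Algebraic representations of ergodic actions and super-rigidity}, arXiv:1311.3696; \emph{An extension of Margulis' super-rigidity theorem}, arXiv:1810.01607.

\bibitem[BM]{BM} P.~G.~Barrientos and D.~Malicet, \emph{Mostly contracting random maps}, arXiv:2412.03729.

\bibitem[BHV]{BHV} B.~Bekka, P.~de la Harpe, and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

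\bibitem[BFH]{BFH} A.~Brown, D.~Fisher, and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. \textbf{196} (2022).

\bibitem[BRW17]{BRW17} A.~Brown, F.~Rodriguez Hertz, and Z.~Wang, \emph{Global smooth and topological rigidity of hyperbolic lattice actions}, Ann. of Math. \textbf{186} (2017).

\bibitem[BRW22]{BRW22} \bysame, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. \textbf{196} (2022).

\bibitem[BRW23]{BRW23} \bysame, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. \textbf{19} (2023).

\bibitem[BRW24]{BRW24} \bysame, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors}, arXiv:2405.16202.

\bibitem[Co]{Co} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739}, Springer, 1979.

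\bibitem[Fi]{Fi} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[FM03]{FM03} D.~Fisher and G.~A.~Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry \textbf{8} (2003).

\bibitem[FM09]{FM09} \bysame, \emph{Local rigidity of affine actions of higher rank groups and lattices}, Ann. of Math. \textbf{170} (2009).

\bibitem[GS]{GS} A.~Gorodnik and R.~Spatzier, \emph{Smooth factors of projective actions of higher-rank lattices and rigidity}, Geom. Topol. \textbf{22} (2018).

\bibitem[KSa]{KSa} B.~Kalinin and V.~Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. \textbf{11} (2017), arXiv:1604.03963.

\bibitem[Ka]{Ka} M.~Kanai, \emph{A new approach to the rigidity of discrete group actions}, Geom. Funct. Anal. \textbf{6} (1996).

\bibitem[KSp]{KSp} A.~Katok and R.~Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. \textbf{216} (1997).

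\bibitem[LMR]{LMR} A.~Lubotzky, S.~Mozes, and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000).

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Me]{Me} K.~Melnick, \emph{Non-stationary smooth geometric structures for contracting measurable cocycles}, Ergodic Theory Dynam. Systems \textbf{39} (2019).

\bibitem[MZ]{MZ} D.~Montgomery and L.~Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[Mo]{Mo} D.~W.~Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem[NZ]{NZ} A.~Nevo and R.~J.~Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. \textbf{156} (2002).

\bibitem[Po]{Po} S.~Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008).

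\bibitem[RWa]{RWa} F.~Rodriguez Hertz and Z.~Wang, \emph{Real-analytic actions of lattices in $\mathrm{SL}(n,\R)$ on compact $n$-manifolds}, arXiv:2611.27055.

\bibitem[RWb]{RWb} \bysame, \emph{Real-analytic actions of higher-rank lattices preserving an ergodic volume}, arXiv:2611.27557.

\bibitem[RuW]{RuW} D.~Ruelle and A.~Wilkinson, \emph{Absolutely singular dynamical foliations}, Comm. Math. Phys. \textbf{219} (2001).

\bibitem[Sc]{Sc} K.~Schmidt, \emph{Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions}, Ergodic Theory Dynam. Systems \textbf{1} (1981).

\bibitem[Sh]{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem[Zi]{Zi} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
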